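\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\hN}{\widehat{N}}
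\newcommand{\hS}{\widehat{S}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sw}{\mathsf{w}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Bialgebraic geometry of the moduli space of curves]{Real geometric transcendence for the uniformization of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Traces of Fuchsian groups make Teichm\"uller space into a real algebraic object, which covers the complex algebraic variety $\cM_g$. We prove that $\cM_g$ has only finitely many bialgebraic subvarieties of positive dimension, and that they are totally geodesic for the Teichm\"uller metric. We also prove that, up to the action of the mapping class group, the lifts of all the non-complete subvarieties of $\cM_g$ have only finitely many Zariski closures. The main step is a finiteness theorem for real algebraic sets invariant under two earthquake flows, which is uniform in the two flows.
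\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and aims of the article}
A compact Riemann surface $X$ of genus $g\geq 2$ can be given by polynomial equations, or as a quotient $\Gamma\backslash\Hp$ of the upper half-plane. Extending \cite{Tam23}, Sheth and Tamiozzo \cite{ST25} determined the real curves in a fixed $X$ that are algebraic in both descriptions. In particular they showed that such curves are finite in number, unless $\Gamma$ is arithmetic.

In this article we let $X$ vary. The equations of $X$ move in the moduli space $\cM_g$, and the traces of the elements of $\Gamma$ move in the Teichm\"uller space $\cT$, which is a component of a real algebraic variety. The uniformization theorem becomes a transcendental map
\[
p\colon \cT\rightarrow \cM_g,
\]
and we ask the following question. \emph{Which polynomial relations can the traces of the Fuchsian group satisfy along an algebraic family of curves?} Our aim is to show that, although there are infinitely many topological types of families in each genus, only finitely many systems of relations occur, as soon as the family degenerates somewhere.

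\subsubsection{Locally symmetric spaces}
The analogous question for a Shimura variety is well understood: bialgebraic subvarieties are totally geodesic \cite{UY11}, and the Zariski closure of the lift of a subvariety is governed by its algebraic monodromy group, cf.\ \cite{KUY18}. These results, like those of \cite{ST25}, rely on taking the Zariski closure of a group of deck transformations inside an algebraic group acting on the universal cover. No such group acts on $\cT$. We will use earthquake flows in its place.

\subsubsection{Earlier work on moduli of curves}
Dumas and Kent \cite{DK09} proved that Bers slices are Zariski dense in the character variety. Klingler and Lerer \cite{KL22} introduced a bialgebraic structure on strata of abelian differentials, given by period coordinates.

The lift of a subvariety of $\cM_g$ is invariant under monodromy, hence our question is related to dynamics on character varieties. Zariski density of monodromy orbits was established for some special families by Katzarkov, Pantev and Simpson \cite{KPS03}, and invariant subvarieties for the four-punctured sphere were studied by Cantat and Loray \cite{CL09}. Unexpected invariants of groups generated by Dehn twists were found by Saadi \cite{Saa24}. Conjectures relating invariant subvarieties to non-abelian Hodge theory and to the Weil--Petersson metric are discussed in \cite{Inv26}.

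On the side of differential geometry, $\cM_g$ contains infinitely many curves that are totally geodesic for the Teichm\"uller metric, but only finitely many totally geodesic subvarieties of higher dimension, by a theorem of Wright \cite{Wri20}. The latter have recently been classified \cite{Jia26, Con26}. For the Weil--Petersson metric, finiteness holds in every positive dimension \cite{HZ26, HLZZ26}. None of the results mentioned in this paragraph is used in our proofs.

\subsection{Overview of the main results}
Fix a closed oriented surface $S$ of genus $g\geq 2$, with Teichm\"uller space $\cT$ and mapping class group $\Mod$. For an essential closed curve $\delta$ on $S$, let $\ell_\delta\colon\cT\rightarrow\R$ be its hyperbolic length and let $t_\delta=2\cosh(\ell_\delta/2)$ be its trace. An \emph{algebraic subset} of $\cT$ is the common zero locus of a set of real polynomials in the functions $t_\delta$. These sets define the Zariski topology on $\cT$, and they are permuted by $\Mod$.

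Let $Z\subset\cM_g$ be a closed irreducible complex algebraic subvariety. A \emph{lift} of $Z$ is an irreducible component $\tZ$ of the complex analytic set $p^{-1}(Z)$. It is unique up to the action of $\Mod$, and its stabilizer $\Gamma_Z\subset\Mod$ is the \emph{monodromy group} of $Z$. We call $Z$ \emph{bialgebraic} if the Zariski closure of $\tZ$ has real dimension $2\dim_{\CC}Z$. For example, a finite cover from $S$ to an oriented hyperbolic orbifold embeds the Teichm\"uller space of the orbifold in $\cT$, and the image is a lift of a bialgebraic subvariety.

\begin{theorem}\label{thm:bialg}
Let $g\geq 2$.
\begin{enumerate}
\item There are only finitely many bialgebraic subvarieties of $\cM_g$ of positive dimension.
\item Every bialgebraic subvariety $Z$ is totally geodesic: the Teichm\"uller geodesic through two distinct points of $\tZ$ is contained in $\tZ$.
\end{enumerate}
\end{theorem}

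The second result controls all the algebraic relations among traces, however large the Zariski closure is.

\begin{theorem}\label{thm:closures}
There are finitely many algebraic subsets $V_1,\ldots,V_r\subsetneq\cT$, depending only on $g$, with the following property. Let $Z\subset\cM_g$ be a closed irreducible subvariety that is not complete or, more generally, whose monodromy group contains a non-trivial multitwist. Then either $\tZ$ is Zariski dense in $\cT$, or its Zariski closure is a translate of one of the $V_i$ by an element of $\Mod$.
\end{theorem}

In particular, in each genus there is a single polynomial $P$ in the traces, not identically zero on $\cT$, that detects all relations: if $Z$ is as in the theorem and $P$ vanishes on no lift of $Z$, then the functions $t_\delta|_{\tZ}$ generate a field of transcendence degree $6g-6$. This holds even if $Z$ is a curve.

Both finiteness statements will be deduced from the next theorem, in which the two multicurves are allowed to depend on $N$. Nash subsets are the analytic branches of algebraic subsets, see \S\ref{ssec:notation}.

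\begin{theorem}\label{thm:quake}
Up to the action of $\Mod$, there are only finitely many irreducible Nash subsets $N\subset\cT$ with the following property: there exist two weighted multicurves with rational weights, which together fill $S$, whose earthquake flows preserve $N$.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item By Theorem \ref{thm:bialg}(2) and Jia's theorem \cite{Jia26}, a bialgebraic subvariety of dimension at least three is a locus of branched covers of all the curves in some $\cM_{h,n}$. By Theorem \ref{thm:bialg}(1), all but finitely many Teichm\"uller curves in $\cM_g$ fail to be bialgebraic.
\item A subvariety of dimension at least $g-1$ is never complete \cite{Dia84}. Thus, for $g=2$, Theorem \ref{thm:closures} covers every subvariety of positive dimension.
\item Two questions are left open. We do not identify the sets $V_i$; by analogy with Shimura varieties one may expect them to be Zariski closures of lifts of bialgebraic subvarieties. Moreover, Theorem \ref{thm:closures} says nothing about complete subvarieties whose monodromy group contains no non-trivial multitwist. No such restriction is needed in Theorem \ref{thm:bialg}.
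\end{enumerate}
\end{remark}

\subsubsection{Proof strategy}
In \S\ref{sec:families} we show that the Nash closure $N$ of $\tZ$ is invariant under two earthquake flows. The passage from a Dehn twist to the corresponding flow is a familiar idea, cf.\ \cite{GX11}. The two multicurves define a quadratic differential $q$, which we may move into a fixed compact set of its stratum using $\mathrm{GL}_2(\R)^+$. The difficulty is that the multicurves then become arbitrarily long, so that the two flows have unbounded algebraic complexity.

Each periodic direction of $q$ gives a system of shear coordinates on $\cT$, with values in a space $Y$ that does not depend on the direction (\S\ref{sec:coord}). In \S\ref{sec:model} we prove that $N$ has the same equations in all these systems. This argument is modelled on the uniqueness of the factorization by slopes in the wall-crossing formula of Kontsevich and Soibelman \cite{KS08}, as interpreted by Gaiotto, Moore and Neitzke \cite{GMN13}; we give a direct proof. It allows us to trade the two long multicurves for the short saddle connections of $q$. In \S\ref{sec:finite} we attach to these finitely many polynomials in one variable, and we show that $N$ is one of the finitely many strata defined by coincidences among their roots. Finally, Theorem \ref{thm:bialg}(2) is proved in \S\ref{sec:geodesic}, by means of grafting.

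\subsection{Notation and conventions}\label{ssec:notation}
\begin{itemize}
\item[-] A \emph{weighted multicurve} is a sum $\lambda=\sum w_ic_i$, with $w_i>0$, of disjoint, pairwise non-isotopic, essential simple closed curves. We put $\ell_\lambda=\sum w_i\ell_{c_i}$. The \emph{earthquake flow} along $\lambda$ twists along each $c_i$ at speed $w_i$. Up to a constant, it is the Hamiltonian flow of $\ell_\lambda$ for the Weil--Petersson form $\omega$ \cite{Wol83}. A \emph{multitwist} is a product of powers of the Dehn twists along such curves $c_i$.
\item[-] Finitely many traces generate the algebra of all traces, and embed $\cT$ as a closed Nash submanifold of a Euclidean space. A \emph{Nash function} is an analytic semialgebraic function, for instance $e^{\ell_\delta}$. A \emph{Nash subset} is a common zero locus of Nash functions; it is irreducible if its ideal is prime. We refer to \cite[Chapter 8]{BCR98} for these notions.
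\item[-] If $N$ is an irreducible Nash subset of dimension $n$, we write $N^{\reg}$ for the set of points where it is an $n$-dimensional analytic submanifold. A Nash function that vanishes on an $n$-dimensional semialgebraic subset of $N$ vanishes on $N$. Hence, if a Nash vector field is tangent to a non-empty open subset of $N^{\reg}$, then it preserves the ideal of $N$, and its flow preserves $N$.
\item[-] For $N\subset\cT$ as above, $E(N)$ is the set of weighted multicurves whose earthquake flow preserves $N$. Twist vector fields are Nash. Therefore $\lambda\in E(N)$ if and only if $d\ell_\lambda$ vanishes on the $\omega$-orthogonal of $T_xN$ for all $x$ in some non-empty open subset of $N^{\reg}$, and in that case it does so for all $x\in N^{\reg}$.
\end{itemize}

\section{From algebraic families to earthquakes}\label{sec:families}

\subsection{Setting and main statement}
Let $Z\subset\cM_g$ be closed, irreducible and of positive dimension, and let $N$ be the smallest Nash subset of $\cT$ containing $\tZ$. It is irreducible, because the smooth locus of $\tZ$ is connected. It is invariant under $\Gamma_Z$, and it has the same Zariski closure as $\tZ$. Since the lifts of $Z$ form a locally finite family, $\Gamma_Z$ acts cocompactly on $\tZ\cap p^{-1}(K)$ for every compact $K\subset\cM_g$.

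\begin{proposition}\label{prop:twoflows}
If $\Gamma_Z$ contains a non-trivial multitwist, then $E(N)$ contains two multicurves with rational weights that together fill $S$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:twoflows}}
Let $T=\prod_{i=1}^r T_{c_i}^{m_i}\in\Gamma_Z$, with all $m_i\neq0$, and write $\ell_i=\ell_{c_i}$. Let $L\subset\R^r$ be the smallest subspace defined over $\Q$ that contains $(\ell_i(x))_i$ for all $x\in N$, and let $L'=\{(m_iv_i)_i\mid v\in L\}$. For $t\in\R^r$ let $\tw_t$ be the twist by $t_i$ along each $c_i$. The point $\tw_t(x)$ is a Nash function of $x$ and of $e^{t_1},\ldots,e^{t_r}$.

\subsubsection{The twists in $L'$ preserve $N$}
By Baire's theorem there is a dense set of $x\in N^{\reg}$ such that $(\ell_i(x))_i$ lies in no proper rational subspace of $L$. For such $x$, the points $(e^{km_i\ell_i(x)})_i$, for $k\in\Z$, are Zariski dense in the connected group $\exp(L')$. The corresponding twists send $x$ to the points of its $T$-orbit, which lie in $N$. A Nash function on $\exp(L')$ with a Zariski dense set of zeros is zero, hence $\tw_t(x)\in N$ for all $t\in L'$. By irreducibility the same holds for all $x\in N$.

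\subsubsection{The space $L'$ contains a positive rational vector}
This is clear if the $m_i$ have the same sign. In general we show that $(1,\ldots,1)\in L'$. It is enough to prove that a relation $\sum n_i\ell_i=0$ on $\tZ$, with $n_i\in\Z$, implies $\sum n_i/m_i=0$.

Let $Q(x,y)$ be the quasi-Fuchsian group with conformal boundary $x\sqcup\bar y$, and let $e^{\lambda_i}$ be the multiplier of $c_i$ in this group, with $\Re\,\lambda_i>0$ and $|\Im\,\lambda_i|\leq\pi$. The function $\prod e^{n_i\lambda_i}$ is holomorphic in $x$ and antiholomorphic in $y$. It equals $1$ on the diagonal of $\tZ\times\tZ$, hence on all of $\tZ\times\tZ$.

Fix $x\in\tZ$. We use the following form of the hyperbolic Dehn filling theorem, see \cite{KT90} and \cite[\S7]{Bro04}. The complement of $\bigcup c_i\times\{0\}$ in $S\times\R$ has a geometrically finite hyperbolic structure with conformal boundary $x\sqcup\bar x$ and $r$ cusps of rank two. For large $k$, the manifold defined by $Q(T^kx,x)$ is obtained from it by Dehn filling with slopes $(1,\epsilon km_i)$, where the sign $\epsilon$ depends only on conventions, and the holonomies of the fillings converge to the holonomy of the cusped manifold. Thus, in $Q(T^kx,x)$, the filling equation for the $i$-th cusp reads
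\[
(\tau_i+o(1)+\epsilon km_i)\lambda_i=\pm2\pi\sqrt{-1},
\]
where $\tau_i\in\Hp$ is the shape of the cusp. The sign is $+$ because $\Re\,\lambda_i>0$. Hence $k\lambda_i$ tends to $2\pi\epsilon\sqrt{-1}/m_i$. The sum $\sum n_i\lambda_i$ lies in $2\pi\sqrt{-1}\,\Z$ and tends to zero, so it vanishes for large $k$. This gives $\sum n_i/m_i=0$.

\subsubsection{A second multicurve}
We have found $c\in E(N)$ with rational weights. The monodromy group of a non-isotrivial family of curves over an algebraic curve is infinite and irreducible \cite{Shi97}, hence it contains a pseudo-Anosov element \cite{Iva92}. Applying this to a curve in $Z$, we find a pseudo-Anosov element $f\in\Gamma_Z$. For large $k$ the multicurves $c$ and $f^k(c)\in E(N)$ fill $S$. \qed

\subsection{Existence of multitwists}

\begin{lemma}\label{lem:multitwist}
If $Z$ is not complete, or if $Z$ is bialgebraic, then $\Gamma_Z$ contains a non-trivial multitwist.
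\end{lemma}

\begin{proof}
If $Z$ is not complete, it contains a curve meeting the boundary of the Deligne--Mumford compactification. A power of the local monodromy at a boundary point is a non-trivial multitwist in $\Gamma_Z$.

Suppose that $Z$ is complete and bialgebraic. Then $\tZ$ is the closure of a union of connected components of $N^{\reg}$, so it is semialgebraic. It is not compact, as $\cT$ is a bounded domain. Choose a semialgebraic path $x(t)$ in $\tZ$ that leaves every compact set as $t\to\infty$. The traces along it are Puiseux series with a common denominator $e$, therefore
\[
\ell_\delta(x(t))=\nu(\delta)\log t+O(1),\qquad \nu(\delta)\in\tfrac1e\Z,
\]
and $\nu$ is not identically zero. By Thurston's compactification of $\cT$, we have $\nu=i(\mu,\cdot)$ for a measured lamination $\mu$. Since $\nu$ takes discrete values, $\mu$ is a weighted multicurve.

Curves disjoint from $\mu$ have bounded length along the path, and the systole is bounded below because $Z$ is compact. Hence, for a pants decomposition containing $\mu$, all the Fenchel--Nielsen coordinates of $x(t)$ are bounded, except the twists along $\mu$. So there are multitwists $T_k$ along $\mu$ such that the sequence $T_k^{-1}x(k)$ is bounded. By cocompactness there are $\gamma_k\in\Gamma_Z$ such that $\gamma_k^{-1}x(k)$ is bounded. The elements $\gamma_k^{-1}T_k$ take finitely many values, whereas the $T_k$ do not. We can therefore find $k,l$ with $\gamma_k\gamma_l^{-1}=T_kT_l^{-1}\neq1$.
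\end{proof}

\section{Coordinates attached to a quadratic differential}\label{sec:coord}

In this section we rewrite the shear coordinates of Thurston and Bonahon in a form that allows us to rotate the direction of a quadratic differential, and we compare different directions. This point of view is that of abelianization \cite{GMN13, Fen15}; see also \cite{CF24}.

\subsection{The space $Y$}\label{ssec:Y}

\subsubsection{Flat geometry}
Let $q\neq 0$ be a holomorphic quadratic differential on a Riemann surface marked by $S$. Let $\hS$ be the double cover of the complement of the zeros on which $dz=\sqrt q$ is defined. Directions on $\hS$ are real numbers, measured by $dz$. A form or class on $\hS$ is \emph{odd} if it changes sign when the sheets are exchanged. Let $H$ be the odd part of $H^1_c(\hS,\R)$. A path $\gamma$ in $\hS$ that is closed or joins two zeros defines a linear form $\alpha\mapsto\alpha(\gamma)$ on $H$. The periods of $dz$ give a class $[dz]\in H\otimes\CC$, which is a local coordinate on the stratum of $q$. We put
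\[
h_\theta=\Im(e^{-i\theta}[dz])\in H,
\]
and we let $\Pi(q)\subset H$ be the plane spanned by these classes.

A \emph{prong} in direction $\theta$ is a germ of ray in $\hS$ that leaves a zero in direction $\theta$. A zero of order $m-2$ has $m$ prongs, whose images in $S$ are cyclically ordered. Prongs move continuously when $\theta$ varies in $\R$, or when $q$ varies in a small ball of its stratum, and we identify them accordingly. Note that replacing $\theta$ by $\theta+\pi$ moves the image of each prong to the next one.

We say that $F\in H$ is \emph{positive on an interval $J$} if it is represented by a closed odd form, constant on each triangle of a triangulation by saddle connections, that is positive on all vectors with direction in $J$. For compact $J$ this is an open condition on $(F,q)$.

\subsubsection{Ideal polygons}
Let $\Delta$ be an ideal hyperbolic polygon, and let $v$ be a unit vector tangent to a side and pointing to a vertex $r$. The \emph{width} of $\Delta$ at $v$ is the length of the horocyclic arc centred at $r$ that joins the foot of $v$ to the other side ending at $r$. Moving $v$ forward by $t$ multiplies the width by $e^{-t}$. Hence the product $u$ of the widths at $v$ and at $-v$ depends only on the side. If the side joins $0$ and $\infty$, and the neighbouring vertices are $0<x_1\leq x_2$, then $u=x_2/x_1$. Therefore
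\begin{equation}\label{eq:u}
u\geq1,
\end{equation}
and the numbers $u$ attached to the sides determine $\Delta$ up to isometry.

\subsubsection{Definition of $Y$}
Consider pairs $(\eta,(s_r))$, where $\eta$ is a closed odd real $1$-form on $\hS$ and, for each prong $r$, the function $s_r$ is a positive solution of $ds_r=-s_r\eta$ near $r$. We continue $s_r$ along paths using this equation. If $r,r'$ are consecutive prongs, then $s_r$ and $s_{r'}$ live on opposite sheets over the sector between them, so that $u_{r,r'}=s_rs_{r'}$ is constant there. We require that, at each zero $P$, the numbers $u_{r,r'}$ be those of an ideal polygon $\Delta_P$ whose vertices are labelled by the prongs at $P$. Let $Y$ be the set of such pairs modulo the relation $(\eta,(s_r))\sim(\eta+df,(e^{-f}s_r))$, for odd functions $f$. We always choose $\eta$ to be a multiple of the angle form near each zero, so that $s_r$ has a value at the origin of any segment leaving that zero.

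By continuation of the functions $s_r$, \emph{the space $Y$ does not depend on $\theta\in\R$, nor on $q$ in a small ball of its stratum}.

The group $H$ acts on $Y$, by adding a form to $\eta$ and keeping the values of the $s_r$ at the zeros. We write the action as $y\mapsto y+\alpha$. The numbers $u_{r,r'}$ determine a pair near each zero up to a unique equivalence. Hence $H$ acts freely and transitively on each fibre of the map $y\mapsto(\Delta_P)_P$.

A \emph{monomial of weight} $\gamma\in H^*$ is a function $f$ on $Y$ with $f(y+\alpha)=e^{-\alpha(\gamma)}f(y)$. For a closed curve $\delta$ in $\hS$ let $L_\delta=\int_\delta\eta$; then $e^{-L_\delta}$ has weight $\delta$. A saddle connection $\gamma$ with direction $\psi\in\R$ determines two prongs $r,r'$ in direction $\psi$, one at each end, lying on opposite sheets. The product
\[
y_{\gamma,\psi}=s_rs_{r'}
\]
is constant along $\gamma$, and it is a monomial of weight $\gamma$. The functions $u_{r,r'}$, together with any finite set of functions $y_{\gamma,\psi}$ whose weights span $H^*$, embed $Y$ in a Euclidean space. This makes $Y$ a Nash manifold.

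\subsection{Shear coordinates}
A direction $\theta$ is \emph{periodic} if $S$ is a union of cylinders and saddle connections in that direction. Let $c_i$ be the core curves, lifted to $\hS$ and oriented in direction $\theta$, and let $\lambda_\theta$ be their sum weighted by the heights of the cylinders. Its Poincar\'e dual in $H$ is $h_\theta$. We put
\[
Y_\theta=\{y\in Y\mid L_{c_i}(y)>0\text{ for all }i\}.
\]
Extend each prong to an infinite \emph{ray}, running just inside the boundary of the cylinder on its left and drifting inwards. Given a hyperbolic metric, let $\nu_\theta$ be the geodesic lamination formed by the curves $c_i$ and by one leaf for each saddle connection, whose two ends spiral like the two rays that start along this saddle connection. Its complement consists of one ideal polygon for each zero, with one spike along each ray.

We identify $\mathrm{PSL}_2(\R)$ with the unit tangent bundle of $\Hp$, the identity being the upward vector at $i$, and we put
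\[
\sa(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
\sn(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
\sn^-(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad
\sw=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The horocyclic arcs in the spikes identify nearby leaves of $\nu_\theta$ isometrically. Hence the unit vectors tangent to the leaves and pointing in direction $\theta$ form a flat principal $\R$-bundle on $\hS$. Choose a section of it, whose values on the two sheets are opposite vectors; we call these values \emph{frames}. In this trivialization the connection is an odd form $\eta$, and the widths of the spikes at the frames are functions $s_r$. We obtain a map $\cT\rightarrow Y$.

\begin{theorem}[Thurston \cite{Thu86}, Bonahon \cite{Bon96}, S\"ozen--Bonahon \cite{SB01}]\label{thm:shear}
This map is a Nash diffeomorphism onto $Y_\theta$. Its inverse $\Psi_\theta\colon Y_\theta\rightarrow\cT$ has the following properties.
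\begin{enumerate}
\item Let $\beta$ be a path in $\hS$ transverse to the direction $\theta$, and let $\mathsf g,\mathsf g'$ be the frames at the ends of a lift of $\beta$ to the universal cover. Then $M_\beta=\mathsf g^{-1}\mathsf g'$ is the ordered product along $\beta$ of the matrices $\sa(\int\eta)$, with a factor $\sn(\pm s_r)$ at each crossing with a ray $r$ on the sheet of $\beta$, and a factor $\sn^-(\pm s_r)$ at each crossing with a ray on the opposite sheet. The sign is $+$ if $\beta$ crosses the direction $\theta$ from left to right, and $-$ otherwise.
\item The form $\Psi_\theta^*\omega$ is the restriction of an $H$-invariant symplectic form on $Y$. Up to a universal constant, the Hamiltonian flow of $L_\delta$ is the translation by the class in $H$ Poincar\'e dual to $\delta$.
\item We have $\ell_{c_i}\circ\Psi_\theta=L_{c_i}$, and the earthquake flow along $\lambda_\theta$ is the translation by the multiples of $h_\theta$.
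\end{enumerate}
\end{theorem}

To match this with the cited references, cut the polygons into ideal triangles. This completes $\nu_\theta$ to a maximal lamination and identifies $Y$ with its vector space of transverse cocycles, on which $H$ acts by translations. The description of the image and the product formula are those of \cite{Bon96}. By \cite{SB01} the form $\omega$ is a multiple of Thurston's intersection form, which gives (2). The values of $s_r$ at the crossings of $\beta$ form finitely many geometric progressions, with ratios $e^{-L_{c_i}}$. Summing them shows that $\Psi_\theta$ is semialgebraic. Note that $\Psi_\theta$ does not change if $q$ is deformed keeping $h_\theta$ fixed, since the foliation in direction $\theta$ then changes only by an isotopy.

\subsection{Expansion of length functions}
Let $\theta$ be periodic, and let $\delta$ be the core curve of a cylinder in a direction $\varphi$ with $0<|\varphi-\theta|<\pi$. A \emph{detour} is an arc $I$ of $\delta$ that goes from a crossing with a ray $r$ on the sheet of $\delta$ to a crossing with a ray $r'$ on the opposite sheet. Let $\gamma_I$ be the path between two zeros that follows $r$, then $I$, then $r'$ backwards. Its three parts have directions $\theta,\varphi,\theta$, and the first and the last have positive length. Let $y_I$ be the product of $e^{-\int_I\eta}$ and of the values of $s_r$ and $s_{r'}$ at the ends of $I$. It is a monomial of weight $\gamma_I$.

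Expanding the trace of the product in Theorem \ref{thm:shear}(1), and writing $\ell_\delta$ for $\ell_\delta\circ\Psi_\theta$, we obtain on $Y_\theta$ the identity
\begin{equation}\label{eq:trace}
2\cosh(\ell_\delta/2)=e^{L_\delta/2}\bigl(1+e^{-L_\delta}+\Sigma_\delta\bigr),\qquad \Sigma_\delta=\sum y_{I_1}\cdots y_{I_k},
\end{equation}
the sum being over the non-empty sets of pairwise disjoint detours. After summation of geometric series, $\Sigma_\delta$ is a polynomial in finitely many $y_I$ and in the functions $(1-e^{-L_{c_i}})^{-1}$, each term of which involves some $y_I$.

\begin{lemma}\label{lem:expansion}
Let $F\in H$ be positive on the closed interval between $\theta$ and $\varphi$. For $y$ in a compact subset of $Y$ and $R$ large, we have
\[
\ell_\delta(y+RF)=L_\delta(y+RF)+\sum_\gamma f_\gamma(y)e^{-RF(\gamma)},
\]
where $f_\gamma$ is a monomial of weight $\gamma$ that does not depend on $F$. The sum is a convergent power series in finitely many monomials on whose weights $F$ is positive. For each weight $\gamma$ that occurs, $h_\varphi(\gamma)$ is non-zero and has the sign of $\theta-\varphi$.
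\end{lemma}

\begin{proof}
For $z=e^{(\ell_\delta-L_\delta)/2}$, equation \eqref{eq:trace} reads
\begin{equation}\label{eq:z}
(z-1)(1-e^{-L_\delta}z^{-1})=\Sigma_\delta.
\end{equation}
The monomials $y_I$, $e^{-L_{c_i}}$ and $e^{-L_\delta}$ tend to $0$ as $R\to\infty$, and $z$ tends to $1$. Hence $\log z$ is the product of $\Sigma_\delta$ and of a convergent power series in $\Sigma_\delta$ and $e^{-L_\delta}$. Every weight is thus a sum of at least one $\gamma_I$ and of non-negative multiples of the $c_i$ and of $\delta$. Now $h_\varphi$ vanishes on segments of direction $\varphi$, and has the sign of $\sin(\theta-\varphi)$ on segments of direction $\theta$.
\end{proof}

\subsection{Comparing two directions}

\begin{lemma}\label{lem:compare}
Let $\theta_0<\theta_1<\theta_0+\pi$ be periodic directions, and let $F\in H$ be positive on $[\theta_0,\theta_1]$. As $R\to+\infty$, the maps
\[
K_R(y)=\Psi_{\theta_1}^{-1}\Psi_{\theta_0}(y+RF)-RF
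\]
converge to the identity of $Y$ in the $C^1$ topology, uniformly on compact sets.
\end{lemma}

\begin{proof}
We first express the coordinates in direction $\theta_1$ through the vertices of the polygons of $\nu_{\theta_1}$. The numbers $u_{r,r'}$ are cross-ratios of these vertices. For a vertex $r$ of a polygon, let $\mathsf f_r$ be the unit vector that points to $r$ along the right side of the spike, at the place where the width is $1$.

Consider the saddle connections in direction $\theta_1$ and, for each cylinder in that direction, one saddle connection crossing it once, with direction in $(\theta_0,\theta_1)$. Their weights span $H^*$, since they cut $S$ into discs. Let $\gamma$ be one of them, with direction $\psi\in(\theta_0,\theta_1]$ and prongs $r,r'$, and denote also by $s_r,s_{r'}$ the values of these functions at the two ends of $\gamma$. In the chart $\Psi_{\theta_1}$ the path $\gamma$ leaves each polygon through the right side of the relevant spike. Hence $\mathsf f_r=\mathsf g\,\sa(\log s_r)$ and $\mathsf f_{r'}=\mathsf g'\sw\,\sa(\log s_{r'})$. Moreover $\gamma$ crosses all the rays on the opposite sheet before any ray on its own sheet, so that $M_\gamma$ has the form $\sn^-(\sigma)\sa(\int_\gamma\eta)\sn(\sigma')$, with $\sigma=\sigma'=0$ if $\psi=\theta_1$. It follows that the upper right entry of $\mathsf f_r^{-1}\mathsf f_{r'}$ satisfies
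\begin{equation}\label{eq:entry}
(\mathsf f_r^{-1}\mathsf f_{r'})_{12}^2=e^{\int_\gamma\eta}/(s_rs_{r'})=1/y_{\gamma,\psi}.
\end{equation}

We now estimate the same quantities at the point $\Psi_{\theta_0}(y+RF)$, working in the chart $\Psi_{\theta_0}$. We write $o(1)$ for a term that tends to zero as $R\to\infty$, uniformly for $y$ in a complex neighbourhood of a given compact set. By Cauchy's estimates, the derivatives of such a term also tend to zero.

Let $\beta$ be a segment with direction in $(\theta_0,\theta_0+\pi)$, on which $F$ is positive, and with no zero in its interior. A ray crossed by $\beta$ has travelled a distance bounded below before the crossing, and $F$ is positive in direction $\theta_0$. Hence the sum of the values $s_r$ over all the crossings is $o(1)$. With $E_{ij}$ denoting the elementary matrices, we get
\begin{equation}\label{eq:M}
M_\beta=e^{\frac12\int_\beta(\eta+RF)}\,(E_{11}+o(1)).
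\end{equation}
The vertex $r$ of a polygon of $\nu_{\theta_1}$ is the endpoint at infinity of the following path: leave the zero $P$ in a direction slightly larger than $\theta_1$, reach the core of the adjacent cylinder, and follow the core forever in direction $\theta_1$. Let $\mathsf g$ be the initial frame of this path. It points to the vertex $r$ of $\Delta_P$ along the left side of the spike, at a position independent of $R$. Applying \eqref{eq:M} to the first segment and to the core, we see that the endpoint of the path is $\mathsf g\cdot[1:o(1)]$. Thus the polygon of $\nu_{\theta_1}$ at $P$ converges to $\Delta_P$, vertex by vertex. In particular the numbers $u_{r,r'}$ of $K_R(y)$ and of $y$ differ by $o(1)$.

For $\gamma$ as above, with end frames $\mathsf g,\mathsf g'$ in the chart $\Psi_{\theta_0}$, we deduce that
\[
\mathsf f_r=\mathsf g\,\sa(\log s_r)\sn(1)(1+o(1)),\qquad \mathsf f_{r'}=\mathsf g'\sw\,\sa(\log s_{r'})\sn(1)(1+o(1)).
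\]
Since $\sn(-1)E_{11}\sw\,\sn(1)=-E_{12}$, equation \eqref{eq:M} gives
\[
\mathsf f_r^{-1}\mathsf f_{r'}=\pm\, y_{\gamma,\psi}(y+RF)^{-1/2}(E_{12}+o(1)).
\]
Comparing with \eqref{eq:entry} we obtain $y_{\gamma,\psi}(K_R(y))=y_{\gamma,\psi}(y)(1+o(1))$. As the functions $u_{r,r'}$ and $y_{\gamma,\psi}$ embed $Y$, the lemma follows.
\end{proof}

\section{Sets invariant under two earthquake flows}\label{sec:model}

\subsection{Setting and main statements}
We call $q$ \emph{arithmetic} if $\Pi(q)$ is defined over $\Q$, that is, if $q$ lies in the $\mathrm{GL}_2(\R)^+$-orbit of a square-tiled surface. In this case a direction $\theta$ is periodic if and only if $h_\theta$ is proportional to a rational class, so periodic directions are dense.

\begin{definition}
Let $N\subset\cT$ be an irreducible Nash subset. An arithmetic differential $q$ is \emph{adapted} to $N$ if it has two non-parallel periodic directions $\theta$ such that $\lambda_\theta\in E(N)$.
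\end{definition}

\begin{proposition}\label{prop:model}
Let $q$ be adapted to $N$. Then $\lambda_\theta\in E(N)$ for every periodic direction $\theta$. Furthermore, there is a unique irreducible Nash subset $\hN\subset Y$, invariant under $\Pi(q)$, such that
\begin{equation}\label{eq:model}
\Psi_\theta^{-1}(N)=\hN\cap Y_\theta
\end{equation}
for every periodic direction $\theta\in\R$.
\end{proposition}

We call $\hN$ the \emph{model} of $N$ at $q$. It has the same dimension as $N$.

\begin{proposition}\label{prop:determines}
Every point of a stratum has a neighbourhood $U$ with the following property. If $q,q'\in U$ are adapted to $N,N'$ respectively, and the two models are equal, then $N=N'$.
\end{proposition}

\subsection{Two directions}
Note that $Y=Y_\theta+\Pi(q)$. Hence a subset of $Y$ invariant under $\Pi(q)$ is determined by its intersection with any $Y_\theta$.

\begin{lemma}\label{lem:two}
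Let $q$ be arithmetic, and let $\theta_0<\theta_1<\theta_0+\pi$ be periodic directions with $\lambda_{\theta_0},\lambda_{\theta_1}\in E(N)$. There is an irreducible Nash subset $\hN\subset Y$, invariant under $\Pi(q)$, that satisfies \eqref{eq:model} for $\theta=\theta_0$ and for $\theta=\theta_1$.
\end{lemma}

\begin{proof}
Let $(\theta,\varphi)$ be either $(\theta_0,\theta_1)$ or $(\theta_1,\theta_0+\pi)$, and let $N_\theta=\Psi_\theta^{-1}(N)$. This set is invariant under $\R h_\theta$. A component $\delta$ of $\lambda_\varphi$ crosses the direction $\theta$ from right to left. At each saddle connection it therefore meets first the rays on the opposite sheet, and then those on its own sheet. So every detour crosses a whole cylinder, and $h_\theta(\gamma_I)>0$. We also have $h_\theta(\delta)>0$ and $h_\theta(c_i)=0$. By \eqref{eq:z}, the function $y\mapsto(\ell_\delta-L_\delta)(y+th_\theta)$ tends to zero with its derivatives as $t\to+\infty$.

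The Hamiltonian vector field of $\ell_{\lambda_\varphi}$ is tangent to $N_\theta^{\reg}$, and so are its translates by $th_\theta$. Letting $t\to+\infty$ and using Theorem \ref{thm:shear}(2), we find that the translation field $h_\varphi$ is tangent to $N_\theta^{\reg}$. Since $Y_\theta$ meets each orbit of $\Pi(q)$ in a convex set, the set $\hN_\theta=N_\theta+\Pi(q)$ satisfies $\hN_\theta\cap Y_\theta=N_\theta$.

Choose an integral class $F\in\Pi(q)$ that is positive on $[\theta_0,\theta_1]$, with $F(c_i)\geq1$ for the cores $c_i$ in direction $\theta$. The set $\hN_\theta$ is the preimage of $N_\theta$ under the Nash map
\[
Y\rightarrow Y_\theta,\qquad y\mapsto y+\log\Bigl(1+\sum e^{-L_{c_i}(y)}\Bigr)F,
\]
hence it is a Nash subset. It is irreducible, being the image of $N_\theta\times\R_{>0}$ under the Nash map $(y,t)\mapsto y+(\log t)F$.

The maps $K_R$ of Lemma \ref{lem:compare} send $\hN_{\theta_0}$ into the closed set $\hN_{\theta_1}$, wherever they are defined. In the limit we get $\hN_{\theta_0}\subset\hN_{\theta_1}$. Both sets are irreducible of the same dimension, so they are equal.
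\end{proof}

\subsection{Intermediate directions}
In the situation of Lemma \ref{lem:two}, let $W\subset H$ be the largest vector subspace that preserves $\hN$. It contains $\Pi(q)$.

\begin{lemma}\label{lem:sandwich}
Let $\varphi\in(\theta_0,\theta_1)$, and let $q^0,q^1$ lie together with $q$ in a small ball of the stratum. Assume that:
\begin{enumerate}
\item for $j=0,1$, the differentials $q^j$ and $q$ have the same class $h_{\theta_j}$;
\item the direction $\varphi$ is periodic for $q^0$ and for $q^1$, with the same multicurve $\lambda$ and the same class $h=h_\varphi$, and $h$ belongs to $W$;
\item some $F\in W$ is positive on $[\theta_0,\theta_1]$ for each of $q,q^0,q^1$.
\end{enumerate}
Then $\lambda\in E(N)$.
\end{lemma}

\begin{proof}
Let $B$ be a connected open subset of $\hN^{\reg}$. For $y\in B$, let $A^j_y\subset T_yY$ be the orthogonal of $T_y\hN$ for the symplectic form given by $\Psi_{\theta_j}$. These orthogonals are preserved by translations in $W$. For small $t$ the class $F_t=F+th$ still satisfies (3).

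By (1) we may compute $\Psi_{\theta_j}$ using $q^j$. Apply Lemma \ref{lem:expansion} to the components of $\lambda$ on $q^j$. The sum of the linear terms has Hamiltonian field proportional to $h\in W$, so its differential vanishes on $A^j_y$. Hence the restriction to $A_y^j$ of the differential of $y\mapsto\ell_\lambda(\Psi_{\theta_j}(y+RF_t))$ has an expansion
\[
\xi_j(y,R,t)=\sum_{(a,b)\in J_j}\xi_{j,a,b}(y)\,e^{-R(a+tb)}.
\]
Here we have grouped the weights $\gamma$ according to $(a,b)=(F(\gamma),h(\gamma))$, and $J_j$ is the set of pairs whose coefficient is not identically zero on $B$. By Lemma \ref{lem:expansion}, we have $b<0$ on $J_0$ and $b>0$ on $J_1$.

If $J_0$ or $J_1$ is empty, then $d\ell_\lambda$ vanishes on the orthogonal of $TN$ over an open subset of $N^{\reg}$, and $\lambda\in E(N)$. Suppose that neither is empty, and let
\[
e_j(t)=\min\{a+tb\mid(a,b)\in J_j\}.
\]
The function $e_0$ is strictly decreasing, and $e_1$ is strictly increasing. Choose $y\in B$ at which none of the coefficients vanishes. For $t$ outside a countable set each minimum is attained only once, and then $\|\xi_j(y',R,t)\|$ is comparable to $e^{-Re_j(t)}$ as $R\to\infty$, uniformly for $y'\in B$ near $y$.

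Let $K_R$ be the map of Lemma \ref{lem:compare} for the class $F_t$. It preserves $\hN$ and matches the two symplectic forms. So it maps $A^0_y$ onto $A^1_{K_R(y)}$, and pulls back $\xi_1(K_R(y),R,t)$ to $\xi_0(y,R,t)$. Since $K_R$ tends to the identity in the $C^1$ topology, we get $e_0(t)=e_1(t)$ for all small $t$ outside a countable set. This is a contradiction.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:model}}
Choose $\theta_0<\theta_1<\theta_0+\pi$ with $\lambda_{\theta_0},\lambda_{\theta_1}\in E(N)$. Lemma \ref{lem:sandwich}, with $q^0=q^1=q$ and $F\in\Pi(q)$, shows that $\lambda_\varphi\in E(N)$ for every periodic $\varphi\in(\theta_0,\theta_1)$. The same argument applies to $(\theta_1,\theta_0+\pi)$. As $\lambda_{\theta+\pi}=\lambda_\theta$, this proves the first assertion. Lemma \ref{lem:two} now applies to any two periodic directions at distance less than $\pi$, and the second assertion follows. \qed

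\subsubsection{Proof of Proposition \ref{prop:determines}}
Let $\hN$ be the common model. Choose periodic directions $\theta_0,\theta_1$ of $q$ close to $0$ and $\pi/2$, and a periodic direction $\varphi$ of $q'$ close to $\pi/4$. Let $q^j$ be the differential whose periods are determined by
\[
h_{\theta_j}(q^j)=h_{\theta_j}(q),\qquad h_\varphi(q^j)=h_\varphi(q').
\]
If $U$ is small then $q^0$ and $q^1$ exist and are close to $q$, and they are arithmetic. The set $\hN$ is invariant under both $\Pi(q)$ and $\Pi(q')$. So the hypotheses of Lemma \ref{lem:sandwich} hold, with $F=\Re(e^{-i\pi/4}[dz])\in\Pi(q)$. We conclude that $q^0$ is adapted to $N$.

The model of $N$ at $q^0$ is $\hN$, because both sets are invariant under $\Pi(q^0)$ and they agree on $Y_{\theta_0}$. The differentials $q^0$ and $q'$ define the same chart $\Psi_\varphi$. Therefore $N=\Psi_\varphi(\hN\cap Y_\varphi)=N'$. \qed

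\section{Finiteness of models}\label{sec:finite}

\subsection{Main statement}
Fix a point $q_*$ of a stratum, not necessarily arithmetic, with attached space $Y$.

\begin{proposition}\label{prop:finite}
There are a neighbourhood $U$ of $q_*$ and a finite collection of Nash subsets of $Y$ that contains the model of $N$ at $q$, for every irreducible Nash subset $N\subset\cT$ and every $q\in U$ adapted to $N$.
\end{proposition}

\subsection{Functions attached to saddle connections}

\begin{lemma}\label{lem:separate}
There is a finite set $\Theta\subset\R$ such that the functions $y_{a,\psi}$, for $\psi\in\Theta$ and $a$ a saddle connection of $q_*$ in direction $\psi$, separate the points of $Y$.
\end{lemma}

\begin{proof}
Triangulate $q_*$ by saddle connections, and consider a triangle with vertices $P_1,P_2,P_3$. On one sheet, its edges $a=P_1P_2$, $b=P_2P_3$ and $c=P_1P_3$ have directions $\psi_a,\psi_b,\psi_c$, which we may choose with $|\psi_a-\psi_b|<\pi$ and $\psi_c$ between $\psi_a$ and $\psi_b$. Rotating across the corners of the triangle, we see that $a$ and $c$ determine the same prong at $P_1$, that $b$ and $c$ determine the same prong at $P_3$, and that $a$ and $b$ determine consecutive prongs $r,r'$ at $P_2$. Continuing all the functions to an interior point of the triangle, we find
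\[
y_{a,\psi_a}\,y_{b,\psi_b}=u_{r,r'}\,y_{c,\psi_c}.
\]
Adding the same multiple of $\pi$ to the three directions, we obtain in this way every pair of consecutive prongs at $P_2$. Any zero can play the role of $P_2$. Hence finitely many functions $y_{a,\psi}$ determine all the polygons $\Delta_P$. The weights of the edges of the triangulation span $H^*$, so the corresponding functions separate the points of each $H$-orbit.
\end{proof}

\subsubsection{Chains}\label{sssec:chains}
Fix $\psi\in\Theta$, and let $\mathcal A$ be the finite set of saddle connections of $q_*$ in direction $\psi$. Lift $a\in\mathcal A$ to a sheet. Starting from $a_0=a$, form a chain $\ldots,a_{-1},a_0,a_1,\ldots$ of saddle connections in direction $\psi$, as long as possible, as follows. For $i\geq0$, the end of $a_{-i-1}$ is the origin of $a_{-i}$, and they make an angle $\pi$ on the right. For $j\geq0$, the end of $a_j$ is the origin of $a_{j+1}$, and they make an angle $\pi$ on the left. Each half of the chain is either finite or periodic. In the second case it runs around the boundary of a cylinder adjacent to $a$.

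Let $r$ be the prong at the origin of $a_{-i}$, and let $A_i$ be the value at the midpoint of $a$ of the function $s_r$, continued along the right side of the chain. Define $A'_j$ in the same way, using the prong at the end of $a_j$ and the left side of the chain. Then $A_iA'_j$ is a positive monomial on $Y$ of weight $a_{-i}+\cdots+a_j$, and $A_0A'_0=y_{a,\psi}$.

Choose a homomorphism $\deg$ from the subgroup of $\R$ generated by the $q_*$-lengths of the elements of $\mathcal A$ to $\Z$, positive on each of these lengths. It exists by rational approximation of the inclusion in $\R$. The degree of a sum of elements of $\mathcal A$ is by definition the degree of its $q_*$-length. We put
\[
\Phi_a(t)=1+\sum_{i,j\geq0}A_iA'_j\,t^{\deg(a_{-i}+\cdots+a_j)}.
\]
If the backward half of the chain runs around a cylinder with core $c$, let $\Lambda(t)=e^{-L_c}t^{\deg c}$; otherwise let $\Lambda(t)=0$. Define $\Lambda'(t)$ in the same way for the forward half. Summing geometric series, we get $\Phi_a=P_a/D_a$, with
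\[
D_a(t)=(1-\Lambda(t))(1-\Lambda'(t)),\qquad P_a(t)=D_a(t)+{\sum_{i,j}}'A_iA'_j\,t^{\deg(a_{-i}+\cdots+a_j)},
\]
where in the last sum a periodic half of the chain is truncated after one period. The polynomials $P_a$ and $D_a$ have constant term $1$, and their coefficients are Nash functions on $Y$.

\begin{lemma}\label{lem:positive}
At every point of $Y$ we have $P_a(t)>0$ for all $t>0$.
\end{lemma}

\begin{proof}
This is clear if $D_a(t)\geq0$. Otherwise we may assume by symmetry that $\Lambda(t)>1>\Lambda'(t)\geq0$, so that $D_a(t)>-\Lambda(t)$. Let $k$ be the period of the backward half of the chain. The saddle connection $a_{-k+1}$ starts at the end of $a$, and the prongs $r,r'$ that define $A_{k-1}$ and $A_0'$ are consecutive. Hence the term $(i,j)=(k-1,0)$ of the sum equals $u_{r,r'}\Lambda(t)$, which is at least $\Lambda(t)$ by \eqref{eq:u}.
\end{proof}

\subsection{The first terms of a length function}
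We keep the notation of \S\ref{sssec:chains}. Let $D$ be an upper bound for the sum of the degrees of all the polynomials $P_a$ and $D_a$.

\begin{lemma}\label{lem:hamiltonians}
There is a neighbourhood $U$ of $q_*$ with the following property. Let $q\in U$ be adapted to $N$, with model $\hN$. Then there are real numbers $w_a>0$, for $a\in\mathcal A$, such that the functions $g_k$ defined by
\[
\sum_{a\in\mathcal A}w_a\log\Phi_a(t)=\sum_{k\geq1}g_kt^k
\]
have Hamiltonian vector fields tangent to $\hN^{\reg}$ for $1\leq k\leq D$.
\end{lemma}

Here $Y$ is equipped with the symplectic form given by any periodic direction of $q$. All these forms coincide, by Lemma \ref{lem:compare} and their invariance under $H$.

\begin{proof}
Fix $B$ larger than the $q_*$-length of every sum of elements of $\mathcal A$ of degree at most $D$. We take $\varepsilon>0$ small in terms of $B$, and then $U$ small in terms of $\varepsilon$ and $B$. For an arithmetic $q\in U$, choose periodic directions $\theta<\psi<\varphi$ of $q$ whose distances from $\psi$ lie between $\varepsilon/2$ and $\varepsilon$. The elements of $\mathcal A$ persist on $q$, and their directions lie strictly between $\theta$ and $\varphi$. Let $F=\Re(e^{-i\psi}[dz])\in\Pi(q)$. We write $\equiv$ for equality modulo monomials whose weight $\gamma$ satisfies $F(\gamma)>B$. We claim that, in the chart $\Psi_\theta$, the expansion of Lemma \ref{lem:expansion} for a component $\delta$ of $\lambda_\varphi$ is
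\begin{equation}\label{eq:claim}
\ell_\delta-L_\delta\equiv2\sum_{a\in\mathcal A}\#(\delta\cap a)\log\Bigl(1+\sum_{i,j\geq0}A_iA_j'\Bigr).
\end{equation}

Only detours $I$ such that $\gamma_I$ has length at most $2B$ matter; we call them short. The curve $\delta$ has length greater than $4B$, since $\varphi$ stays away from the directions of the finitely many saddle connections of length at most $4B$. In particular $e^{-L_\delta}\equiv0$.

Let $\mathcal G$ be the union of the zeros and of the elements of $\mathcal A$. Consider a path on $q$ of length at most $4B$, with ends on $\mathcal G$, made of segments with directions in $[\theta,\varphi]$. As $\varepsilon\to0$ and $q\to q_*$, any limit of such paths is a path of direction $\psi$ on $q_*$ with ends on $\mathcal G$, so it is contained in $\mathcal G$. Our path therefore runs along a sequence of elements of $\mathcal A$, passing each intermediate zero on a side where the angle is close to $\pi$. In the developed picture these elements form a broken line, all of whose edges have directions strictly between $\theta$ and $\varphi$. This has two consequences.

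First, a line of direction $\varphi$ meets such a broken line at most once. Hence two points of $\delta\cap\mathcal G$ are at distance greater than $4B$ along $\delta$.

Second, if $I$ is a short detour, then the first part of $\gamma_I$ lies on the right of the broken line and the last part lies on its left. So $I$ contains exactly one point $x\in\delta\cap\mathcal G$. If $x\in a$, then $\gamma_I$ follows the chain of $a$ from the origin of some $a_{-i}$ to the end of some $a_j$, and $y_I=A_iA'_j$. Conversely, take $x\in\delta\cap a$ and $i,j$ with $F(a_{-i}+\cdots+a_j)\leq B$. The developed vector from the origin of $a_{-i}$ to $x$ is a positive combination of $e^{i\theta}$ and $e^{i\varphi}$. The two corresponding segments lie in a thin collar on the right of the chain, which contains no zero. Hence the ray from the origin of $a_{-i}$ meets $\delta$ before $x$. In the same way the ray from the end of $a_j$ meets $\delta$ after $x$, and we obtain a unique short detour through $x$ with indices $(i,j)$.

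Two short detours are thus disjoint if and only if they contain different points of $\delta\cap\mathcal G$. Therefore
\[
1+\Sigma_\delta\equiv\prod_{a\in\mathcal A}\Bigl(1+\sum_{i,j\geq 0}A_iA'_j\Bigr)^{\#(\delta\cap a)},
\]
and \eqref{eq:claim} follows from \eqref{eq:z}. Sum \eqref{eq:claim} over the components of $\lambda_\varphi$, with their weights. The coefficient of the logarithm attached to $a$ becomes $w_a=2|h_\varphi(a)|>0$.

Now assume that $q$ is adapted to $N$, and let $y\in\hN^{\reg}$. By Proposition \ref{prop:model}, for all large $R$ the differential of $\ell_{\lambda_\varphi}$ at $y+RF$ vanishes on the translate of the orthogonal of $T_y\hN$. The same holds for the linear term, because $h_\varphi\in\Pi(q)$. By uniqueness of the expansion in $R$, for every real number $v$ the sum of the terms with $F(\gamma)=v$ has Hamiltonian field tangent to $\hN$ at $y$.

Finally, there are only finitely many sums of elements of $\mathcal A$ of $q_*$-length at most $2B$. If $U$ is small, these include all the sums with $F\leq B$, any two of them with the same value of $F$ have the same $q_*$-length and hence the same degree, and those of degree at most $D$ satisfy $F\leq B$. So, for $k\leq D$, the function $g_k$ is obtained by adding finitely many of the sums considered in the previous paragraph.
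\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}

\subsubsection{A stratification of $Y$}
By Lemma \ref{lem:separate} and semialgebraic stratification \cite[Chapter 9]{BCR98}, we can partition $Y$ into finitely many connected Nash submanifolds $C$ with the following properties.
\begin{enumerate}
\item The functions $y_{a,\psi}$, for $\psi\in\Theta$, define an immersion of $C$.
\item For each $\psi\in\Theta$ there are analytic functions $\tau_1,\ldots,\tau_m\colon C\rightarrow\CC^\times$, with distinct values at every point, whose inverses are all the roots of the polynomials $P_a$ and $D_a$ attached to $\psi$. The multiplicity of each root in each polynomial is constant on $C$.
\end{enumerate}
This partition depends only on $q_*$. Let $U$ be a neighbourhood of $q_*$ on which Lemma \ref{lem:hamiltonians} holds for every $\psi\in\Theta$. We will show that every model at a point of $U$ is the Nash closure of a stratum.

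\begin{lemma}\label{lem:vandermonde}
Choose any positive weights $w_a$ for each $\psi\in\Theta$. If a tangent vector $v$ to a stratum $C$ is annihilated by the differentials of all the resulting functions $g_k$, for $\psi\in\Theta$ and $k\leq D$, then $v=0$.
\end{lemma}

\begin{proof}
Fix $\psi$. On $C$ we have
\[
g_k=-\frac1k\sum_{j=1}^m\mu_j\tau_j^k,\qquad\text{where }\ \mu_j=\sum_aw_a\,\mathrm{ord}_{t=1/\tau_j}\Phi_a(t)
\]
is constant. Since $m\leq D$, the non-vanishing of the Vandermonde determinant gives $\mu_j\,d\tau_j(v)=0$ for every $j$.

If $1/\tau_j$ is a positive root of some $D_a$, then by Lemma \ref{lem:positive} it is a root of no $P_b$. Hence $\mu_j<0$ and $d\tau_j(v)=0$. Every root of $D_a$ is the product of a positive root and of a constant root of unity, so the same conclusion holds for it. If $1/\tau_j$ is a root of no $D_a$, then $\mu_j>0$, and again $d\tau_j(v)=0$. Thus all the Taylor coefficients of $\Phi_a$ have derivative zero along $v$. The coefficient of $t^{\deg a}$ is $y_{a,\psi}$, so $v=0$ by property (1).
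\end{proof}

\subsubsection{Conclusion of the proof}
Let $q\in U$ be adapted to $N$, with model $\hN$ of dimension $n$. Some stratum $C$ contains a non-empty open subset of $\hN^{\reg}$; let $y$ be a point of this subset. The functions $g_k$ provided by Lemma \ref{lem:hamiltonians} have Hamiltonian fields in $T_y\hN$, so their differentials at $y$ span a space of dimension at most $n$. By Lemma \ref{lem:vandermonde} we get $\dim C\leq n$. Hence $\dim C=n$, and $\hN$ contains an open subset of $C$. By analytic continuation it contains $C$. Being irreducible of dimension $n$, it is the Nash closure of $C$. \qed

\begin{remark}
The proof shows that $T_y\hN=T_yC$ meets its orthogonal trivially. Thus every set $N$ as in Theorem \ref{thm:quake} is symplectic at its general point.
\end{remark}

\subsection{Proof of the finiteness theorems}

\subsubsection{Proof of Theorem \ref{thm:quake}}
Two weighted multicurves with rational weights that fill $S$ are the horizontal and vertical multicurves of a quadratic differential $q$, obtained by placing a rectangle with rational sides at each intersection point. If they belong to $E(N)$ then $q$ is adapted to $N$, and so is every point of its $\mathrm{GL}_2(\R)^+$-orbit.

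There are finitely many strata of quadratic differentials over $\cM_g$, and each contains a compact set that meets every $\mathrm{GL}_2(\R)^+$-orbit, by the non-divergence theorem of Minsky and Weiss \cite[\S6]{MW02}. Cover these compact sets by the images of finitely many open sets $U$ of marked differentials, on each of which Propositions \ref{prop:determines} and \ref{prop:finite} hold. After translating $N$ by an element of $\Mod$, one of these sets $U$ contains a differential adapted to $N$. For each $U$ there are finitely many possible models, and each model determines $N$. \qed

\subsubsection{Proof of Theorem \ref{thm:closures}}
By Lemma \ref{lem:multitwist} and Proposition \ref{prop:twoflows}, the Nash closure of $\tZ$ is one of the sets in Theorem \ref{thm:quake}. Choose representatives of these sets modulo $\Mod$, and let the $V_i$ be those of their Zariski closures that are different from $\cT$. \qed

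\subsubsection{Proof of Theorem \ref{thm:bialg}(1)}
Let $Z$ be bialgebraic of positive dimension. By the same three results, there are finitely many possibilities for the Nash closure $N$ of $\tZ$, modulo $\Mod$. The set $\tZ$ is the closure of a union of connected components of $N^{\reg}$, and these components are finite in number. \qed

\section{Bialgebraic subvarieties are totally geodesic}\label{sec:geodesic}

\subsection{Setting}
Let $Z$ be bialgebraic of dimension $d>0$, and let $N$ be the Nash closure of $\tZ$. By \S\ref{sec:families} there is a weighted multicurve $c\in E(N)$. For $x\in\cT$ and a non-zero measured foliation $\mu$, let $q(x,\mu)$ be the quadratic differential on $x$ with horizontal foliation $\mu$ \cite{HM79}. We will use twice the following observation.

\begin{lemma}\label{lem:onto}
Let $C$ be a complex analytic space of dimension $d$. Every proper, continuous, injective map $C\rightarrow\tZ$ is surjective.
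\end{lemma}

\begin{proof}
The map identifies $C$ with a closed subset of $\tZ$, so it is injective on Borel--Moore homology in the top degree $2d$. The image of the fundamental class of $C$ is therefore a non-zero multiple of that of $\tZ$, whose support is all of $\tZ$.
\end{proof}

\subsection{Grafting}
The next argument rests on the relation between grafting and extremal length studied in \cite{Tan97, McM98}.

\begin{lemma}\label{lem:strebel}
For every $x\in\tZ$, the Teichm\"uller disc of $q(x,c)$ is contained in $\tZ$.
\end{lemma}

\begin{proof}
The earthquake path along $c$ through a point $x'$ extends to a holomorphic map $z\mapsto\mathrm{eq}_{zc}(x')\in\cT$, defined near the closed upper half-plane and real analytic in $x'$ \cite{McM98}. For $t>0$ the map $\mathrm{eq}_{itc}$ is the grafting map $\gr_{tc}$, which is a homeomorphism of $\cT$ \cite{SW02}. Near a general point of $\tZ$ the sets $\tZ$ and $N$ coincide, so there $\mathrm{eq}_{zc}(x')\in\tZ$ for small real $z$. As $\tZ$ is complex analytic, this holds for all $z$, and then for all $x'\in\tZ$. By Lemma \ref{lem:onto} we have $\gr_{tc}(\tZ)=\tZ$.

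Write $x=\gr_{tc}(x_t)$ with $x_t\in\tZ$, and let $\phi_t(z)=\mathrm{eq}_{tzc}(x_t)$. These are holomorphic maps $\Hp\rightarrow\tZ$ with $\phi_t(i)=x$. They do not increase the Kobayashi distance, which on $\cT$ is the Teichm\"uller distance. Hence they converge, along a sequence $t\to\infty$, to a holomorphic map $\phi\colon\Hp\rightarrow\tZ$.

For a weighted multicurve $\lambda$ we have
\[
\ell_\lambda(x')-4\pi(g-1)\leq\Ext_\lambda(\gr_\lambda(x'))\leq\ell_\lambda(x').
\]
The upper bound comes from the moduli of the grafted cylinders. The lower bound comes from the grafted metric, in which $\lambda$ has length $\ell_\lambda(x')$ and the area is $\ell_\lambda(x')+4\pi(g-1)$. Taking $\lambda=tsc$ and $x'=x_t$, we get $t^2s^2\Ext_c(\phi_t(is))=ts\,\ell_c(x_t)+O(1)$. Comparing with the case $s=1$ and letting $t\to\infty$, we obtain
\[
\Ext_c(\phi(is))=\Ext_c(x)/s.
\]
For $s>1$ the distance from $x$ to $\phi(is)$ is at most $\frac12\log s$. So $c$ realizes the supremum in Kerckhoff's formula for this distance \cite{Ker80}. This forces $\phi(is)$ to be the point at distance $\frac12\log s$ on the Teichm\"uller ray from $x$ that contracts $c$. The Teichm\"uller disc of $q(x,c)$ thus meets the analytic set $\tZ$ along a ray, and it is contained in $\tZ$.
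\end{proof}

\subsection{Proof of Theorem \ref{thm:bialg}(2)}
Let $\mathcal E$ be the set of non-zero measured foliations $\mu$ such that the Teichm\"uller disc of $q(x,\mu)$ is contained in $\tZ$ for every $x\in\tZ$. It is closed, it is invariant under scaling and under $\Gamma_Z$, and it contains $c$.

\subsubsection{The set $\mathcal E$ is large}
We claim that $\mathcal E$ contains all the directional foliations of any Teichm\"uller disc contained in $\tZ$. For almost every direction, the foliation $\mu$ is minimal and uniquely ergodic, and the ray contracting $\mu$ returns to a compact subset of $\cM_g$ at arbitrarily large times \cite{KMS86}. Let $x_k$ be the corresponding points of the ray. There are $\gamma_k\in\Gamma_Z$ such that $\gamma_k^{-1}x_k$ is bounded. Then $\Ext_{\gamma_kc}(x_k)$ is bounded, while $\Ext_\mu(x_k)$ tends to zero. Since
\[
i(\gamma_kc,\mu)^2\leq\Ext_{\gamma_kc}(x_k)\,\Ext_\mu(x_k),
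\]
every projective limit of the multicurves $\gamma_kc$ has intersection number zero with $\mu$, hence it is proportional to $\mu$. So $\mu\in\mathcal E$, and the claim follows because $\mathcal E$ is closed.

For $x'\in\tZ$, let $\mu(x')$ be the vertical foliation of $q(x',c)$. By Lemma \ref{lem:strebel} and the claim, it belongs to $\mathcal E$. The map $x'\mapsto\mu(x')$ is continuous. It is injective, because a quadratic differential is determined by its horizontal and vertical foliations.

\subsubsection{Conclusion of the proof}
We finish with a dimension count, similar to the one used in \cite{MMW17}. The set of quadratic differentials whose Teichm\"uller disc maps into $Z$ is closed and invariant under $\mathrm{GL}_2(\R)^+$. A closed invariant subset of a stratum is a finite union of affine invariant submanifolds \cite{EMM15}, and these are algebraic varieties \cite{Fil16}. Hence, for $x\in\tZ$, the differentials on $x$ that lie in this set form, together with $0$, a complex algebraic cone $C_x$. It contains $q(x,\mu(x'))$ for all $x'\in\tZ$, so $\dim_{\CC}C_x\geq d$.

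Suppose that $x$ lies on no other lift of $Z$. Then the discs of the elements of $C_x$ are contained in $\tZ$. Teichm\"uller's homeomorphism, which sends a differential $q$ on $x$ to the point at distance $\|q\|$ on its ray, restricts to a proper injective map $C_x\rightarrow\tZ$. Therefore $\dim_{\CC}C_x=d$, and the map is surjective by Lemma \ref{lem:onto}. So the geodesic through $x$ and any other point of $\tZ$ is contained in $\tZ$. Such points $x$ are dense in $\tZ$, and the general case follows by continuity. \qed

\begin{thebibliography}{HLZZ26}

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Ergeb. Math. Grenzgeb. (3), vol.~36, Springer, 1998.

\bibitem[Bon96]{Bon96} F.~Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{5} (1996), 233--297.

\bibitem[Bro04]{Bro04} K.~Bromberg, \emph{Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives}, J. Amer. Math. Soc. \textbf{17} (2004), 783--826.

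\bibitem[CF24]{CF24} A.~Calderon and J.~Farre, \emph{Shear-shape cocycles for measured laminations and ergodic theory of the earthquake flow}, Geom. Topol. \textbf{28} (2024).

\bibitem[CL09]{CL09} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009), 2927--2978.

\bibitem[Con26]{Con26} \emph{Contractive orbit closures and the classification of totally geodesic submanifolds of Teichm\"uller space}, preprint, arXiv:2612.29359.

\bibitem[Dia84]{Dia84} S.~Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal M_g$}, Duke Math. J. \textbf{51} (1984), 405--408.

\bibitem[DK09]{DK09} D.~Dumas and A.~Kent, \emph{Bers slices are Zariski dense}, J. Topol. \textbf{2} (2009), 373--379.

\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. (2) \textbf{182} (2015), 673--721.

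\bibitem[Fen15]{Fen15} A.~Fenyes, \emph{A dynamical perspective on shear-bend coordinates}, preprint, arXiv:1510.05757.

\bibitem[Fil16]{Fil16} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. (2) \textbf{183} (2016), 681--713.

\bibitem[GMN13]{GMN13} D.~Gaiotto, G.~Moore and A.~Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013), 239--403.

\bibitem[GX11]{GX11} W.~Goldman and E.~Xia, \emph{Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 591--608.

\bibitem[HLZZ26]{HLZZ26} Hu, Li, Zhang and Zuo, \emph{A characterization of Teichm\"uller totally geodesic subvarieties and finiteness of Weil--Petersson totally geodesic subvarieties in $\mathcal M_{g,n}$}, preprint, arXiv:2612.24495.

\bibitem[HM79]{HM79} J.~Hubbard and H.~Masur, \emph{Quadratic differentials and foliations}, Acta Math. \textbf{142} (1979), 221--274.

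\bibitem[HZ26]{HZ26} T.~Hu and K.~Zuo, \emph{Finiteness of algebraic Weil--Petersson totally geodesic curves in pointed moduli spaces}, preprint, arXiv:2610.35086.

\bibitem[Inv26]{Inv26} \emph{Invariant subvarieties, reflection groups, and non-abelian Hodge theory}, preprint, arXiv:2612.23333.

\bibitem[Iva92]{Iva92} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr., vol.~115, Amer. Math. Soc., 1992.

\bibitem[Jia26]{Jia26} L.~Jia, \emph{Totally geodesic submanifolds of Teichm\"uller space in complex dimension at least three}, preprint, arXiv:2609.15602.

\bibitem[Ker80]{Ker80} S.~Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980), 23--41.

\bibitem[KL22]{KL22} B.~Klingler and L.~Lerer, \emph{Abelian differentials and their periods: the bi-algebraic point of view}, preprint, 2022.

\bibitem[KMS86]{KMS86} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. (2) \textbf{124} (1986), 293--311.

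\bibitem[KPS03]{KPS03} L.~Katzarkov, T.~Pantev and C.~Simpson, \emph{Density of monodromy actions on non-abelian cohomology}, Adv. Math. \textbf{179} (2003), 155--204.

\bibitem[KS08]{KS08} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, preprint, arXiv:0811.2435.

\bibitem[KT90]{KT90} S.~Kerckhoff and W.~Thurston, \emph{Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. \textbf{100} (1990), 25--47.

\bibitem[KUY18]{KUY18} B.~Klingler, E.~Ullmo and A.~Yafaev, \emph{Bi-algebraic geometry and the Andr\'e--Oort conjecture}, in Algebraic geometry: Salt Lake City 2015, Proc. Sympos. Pure Math., vol.~97.2, 2018, 319--359.

\bibitem[McM98]{McM98} C.~McMullen, \emph{Complex earthquakes and Teichm\"uller theory}, J. Amer. Math. Soc. \textbf{11} (1998), 283--320.

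\bibitem[MMW17]{MMW17} C.~McMullen, R.~Mukamel and A.~Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. (2) \textbf{185} (2017), 957--990.

\bibitem[MW02]{MW02} Y.~Minsky and B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. \textbf{552} (2002), 131--177.

\bibitem[Saa24]{Saa24} F.~Saadi, \emph{Non-ergodicity on the $\mathrm{SU}(2)$-character varieties}, arXiv:2404.00372.

\bibitem[SB01]{SB01} Y.~S\"ozen and F.~Bonahon, \emph{The Weil--Petersson and Thurston symplectic forms}, Duke Math. J. \textbf{108} (2001), 581--597.

\bibitem[Shi97]{Shi97} H.~Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. \textbf{122} (1997), 541--549.

\bibitem[ST25]{ST25} A.~Sheth and M.~Tamiozzo, \emph{Real geometric transcendence for uniformization maps of algebraic Riemann surfaces}, arXiv:2508.14645.

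\bibitem[SW02]{SW02} K.~Scannell and M.~Wolf, \emph{The grafting map of Teichm\"uller space}, J. Amer. Math. Soc. \textbf{15} (2002), 893--927.

\bibitem[Tam23]{Tam23} M.~Tamiozzo, \emph{Special curves in modular surfaces}, Canad. Math. Bull. \textbf{66} (2023).

\bibitem[Tan97]{Tan97} H.~Tanigawa, \emph{Grafting, harmonic maps and projective structures on surfaces}, J. Differential Geom. \textbf{47} (1997), 399--419.

\bibitem[Thu86]{Thu86} W.~Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, preprint, 1986, arXiv:math/9801039.

\bibitem[UY11]{UY11} E.~Ullmo and A.~Yafaev, \emph{A characterization of special subvarieties}, Mathematika \textbf{57} (2011), 263--273.

\bibitem[Wol83]{Wol83} S.~Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. (2) \textbf{117} (1983), 207--234.

\bibitem[Wri20]{Wri20} A.~Wright, \emph{Totally geodesic submanifolds of Teichm\"uller space}, J. Differential Geom. \textbf{115} (2020), 565--575.

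\end{thebibliography}

\end{document}
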